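\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\BL}{\mathbf{L}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\Fk}{\mathfrak{k}}
\newcommand{\Fc}{\mathfrak{c}}
\newcommand{\Fl}{\mathfrak{l}}
\newcommand{\de}{\,\mathrm{d}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
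\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[Property $(\tau)$ on non-congruence quotients]{Property $(\tau)$ for periodic orbits on non-congruence quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the periodic orbits of a simple Lie group $H$ on an arbitrary arithmetic quotient have a uniform spectral gap, provided that $H$ is not locally isomorphic to $\SO(n,1)$. No congruence assumption is made. The new case is $H=\SU(n,1)$, $n\geq 2$, where property (T) fails.
We show that a connected cover of degree $d$ of a congruence complex hyperbolic $n$-manifold $M$ has first eigenvalue $\gg_n d^{-2}$, and that a non-separating hypersurface in $M$ has volume $\gg_n\vol(M)$.
Both statements are false for real hyperbolic manifolds.
The proof combines the eigenvalue bounds of Bergeron and Clozel with a majority vote over large spheres.
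\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a semisimple Lie group, let $\Gamma<G$ be a lattice, and let $H<G$ be a connected semisimple subgroup without compact factors.
An orbit $xH$ in $X=\Gamma\backslash G$ is \emph{periodic} if it carries an $H$-invariant probability measure.
For congruence lattices, Einsiedler, Margulis, and Venkatesh \cite{EMV} proved that periodic orbits equidistribute at a polynomial rate when $H$ has finite centralizer, and Wieser \cite{Wieser} removed the condition on the centralizer.
These works, like the adelic results in \cite{ELMW}, are built on the following theorem, which originates with Selberg and was completed by Clozel \cite{Clozel}.

\begin{theorem}[Property $(\tau)$]\label{thm:tau}
If $\Gamma$ is a congruence lattice, then the representations of $H$ on $L^2_0(xH)$ have a spectral gap that is uniform over all periodic orbits $xH\subset X$.
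\end{theorem}

The conclusion is purely dynamical: it says that all periodic orbits in $X$ mix at a common exponential rate.
One would therefore like to know whether it holds for every lattice.
The automorphic methods behind Theorem~\ref{thm:tau} do not apply to non-congruence groups.

We work in the following setting.
\begin{itemize}
\item $\G$ is a connected semisimple $\Q$-group, realized as a matrix group, and $\pi:\G(\R)^+\to G$ is a surjective homomorphism of Lie groups with compact kernel. We put $\Gamma_0=\pi(\G(\Z)\cap\G(\R)^+)$.
\item $\Gamma<G$ is \emph{any} subgroup commensurable with $\Gamma_0$.
\item $H<G$ is a connected noncompact Lie subgroup with simple Lie algebra, and $B\subset H$ is a compact neighborhood of the identity.
\end{itemize}

\begin{theorem}[Uniform spectral gap on arithmetic quotients]\label{thm:main}
Suppose that $H$ is not locally isomorphic to $\SO(n,1)$ for any $n$.
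Then there exists $c>0$ such that for every periodic orbit $xH\subset X$ and every $f\in L^2_0(xH)$
\begin{align*}
\sup_{h\in B}\|h.f-f\|\geq c\|f\|.
\end{align*}
One may take $c\gg_{H,B}[\Gamma_0:\Gamma\cap\Gamma_0]^{-1}$.
\end{theorem}

If $H$ has Kazhdan's property (T), there is nothing to prove.
The content of the theorem is thus the case where $H$ is locally isomorphic to $\SU(n,1)$ with $n\geq2$.
These groups have the Haagerup property, and many of their arithmetic lattices have non-congruence subgroups with arbitrarily small spectral gap \cite{Kazhdan}.
We do not settle the question for $\SO(n,1)$. The mechanism behind Theorem~\ref{thm:main} is provably absent there, see \S\ref{sec:sharp}.

\subsection{A special case: Complex hyperbolic manifolds}\label{sec:intro-ball}
We normalize complex hyperbolic space $\Hyp^n_\C$ to have sectional curvatures in $[-4,-1]$.
For an orbifold $M$ of finite volume, $\lambda_1(M)$ denotes the bottom of the spectrum of the Laplacian on $L^2_0(M)$.
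The geometric form of Theorem~\ref{thm:main} needs no arithmeticity.

\begin{theorem}\label{thm:geodesic}
Let $M$ be a complex hyperbolic manifold of finite volume.
There exists $c(M)>0$ such that $\lambda_1(Y)\geq c(M)$ for every immersed complex totally geodesic submanifold $Y$ of finite volume and complex dimension at least two.
\end{theorem}

Here $Y$ is the quotient of a complex totally geodesic subspace of the universal cover by its stabilizer in $\pi_1(M)$.
Theorems~\ref{thm:main} and~\ref{thm:geodesic} follow from a bound that holds for all finite covers of congruence quotients.

\begin{theorem}[Arbitrary covers]\label{thm:covers}
Let $n\geq2$ and let $\Lambda<\PU(n,1)$ be a congruence lattice. Every subgroup $\Delta<\Lambda$ of finite index $d$ satisfies
\begin{align*}
\lambda_1(\Delta\backslash\Hyp^n_\C)\gg_n d^{-2}.
\end{align*}
\end{theorem}

The constant does not depend on $\Lambda$, and the exponent $2$ is optimal.
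The same argument shows that congruence quotients have no small cuts.
We write $\Haus^{j}$ for the $j$-dimensional Hausdorff measure.

\begin{theorem}[Hypersurfaces]\label{thm:cuts}
For every $n\geq2$ there exists $c_n>0$ with the following property.
Let $M$ be a congruence complex hyperbolic manifold of complex dimension $n$, and let $Z\subset M$ be a closed set with
\begin{align*}
\Haus^{2n-1}(Z)<c_n\vol(M).
\end{align*}
Then $M\setminus Z$ has a component $U$ such that $\pi_1(U)\to\pi_1(M)$ is surjective and $\vol(M\setminus U)\ll_n\Haus^{2n-1}(Z)$.
\end{theorem}

In particular, when $M$ is closed, its homological systole in codimension one is at least $c_n\vol(M)$ for every coefficient group (Corollary~\ref{cor:systole}).

\subsection{Some context}\label{sec:context}
A periodic orbit on an arithmetic quotient is, in essence, a cover of bounded degree of a periodic orbit on a congruence quotient.
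It is explained in the introduction of \cite{EMV} how to lift equidistribution along such a cover, using mixing on the ambient space.
That argument gives no information on the spectrum of the orbit.
Indeed, spectral gaps do not lift in general: crossing the two copies of a single edge turns two copies of an expander graph into a connected double cover with a bottleneck.
Theorem~\ref{thm:covers} says that congruence complex hyperbolic manifolds admit no such construction.

Conclusions like those of Theorems~\ref{thm:covers} and~\ref{thm:cuts} are familiar in the presence of property (T).
For simplicial complexes, linear cosystolic bounds were derived from local expansion by Kaufman, Kazhdan, and Lubotzky \cite{KKL} and by Evra and Kaufman \cite{EvraKaufman}.
Bader and Sauer \cite{BaderSauer} proved waist inequalities for manifolds with Kazhdan fundamental group.
Closest to the present article is the work of Fr\k{a}czyk and Lowe \cite{FraczykLowe}.
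They obtain linear lower bounds for the volumes of minimal submanifolds in certain Kazhdan locally symmetric spaces, by playing volume growth against the decay of matrix coefficients.
We use the same principle, with a different source for the growth estimate (see \S\ref{sec:ideas}).
Cuts in K\"ahler manifolds were studied from another angle by Delzant and Gromov \cite{DelzantGromov}.

\begin{remark}[External input]\label{rem:input}
We use automorphic forms only through the bound of Bergeron and Clozel stated in Theorem~\ref{thm:BC}.
For $n=2$, and for lattices defined by Hermitian forms over CM fields, what we need goes back to Rogawski's work on unitary groups in three variables.
For the other lattices it rests on the endoscopic classification of Arthur and Mok, and our results inherit this dependence.
For non-arithmetic $M$, Theorem~\ref{thm:geodesic} also uses the finiteness theorem of Bader, Fisher, Miller, and Stover \cite{BFMS}.
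\end{remark}

\subsection{Some ideas of the proof of Theorem~\ref{thm:main}}\label{sec:ideas}
The following outline is not used in the proofs.
Suppose that a double cover of a congruence quotient $M$ has a bottleneck.
We can then choose a sheet over each point of $M$ so that the choice is locally constant outside a set $E$ of small relative measure $\varepsilon$.
We want to correct this choice to a locally constant one, which shows that the cover is disconnected.

To do so, each point $x$ consults the sphere of a large fixed radius $t$ around it.
The sheets chosen on the sphere are transported to $x$ along the radii, and $x$ adopts the majority.
Iterated majority votes are a standard device in coding theory \cite{BLR,SipserSpielman}.
Two estimates show that the vote improves the choice.

\subsubsection{A close vote requires many defects}
As $t$ grows, the sphere in $\Hyp^n_\C$ is stretched by $e^{t}$ along its contact distribution and by $e^{2t}$ in the transverse direction.
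The contact distribution is bracket generating, so any two points of the sphere are joined inside it by a path of length $\ll e^t$.
Consequently, if the vote at $x$ is close, then $E$ occupies a proportion $\gg e^{-t}$ of the sphere.
This is a discretized subelliptic Poincar\'e inequality \cite{Jerison}, and the same geometry underlies Pansu's computation of the conformal dimension of the boundary \cite{Pansu}.

\subsubsection{Few spheres contain many defects}
If averages over spheres have norm $\ll e^{-\vartheta t}$ on $L^2_0(M)$, Chebyshev's inequality bounds the measure of the set of such $x$ by a constant times
\begin{align*}
e^{2t}\big(\varepsilon^2+e^{-2\vartheta t}\varepsilon\big).
\end{align*}
When $\vartheta>1$, this is at most $\varepsilon/2$ for suitable $t$ and all small $\varepsilon$, and we can iterate.
The bounds of Bergeron and Clozel provide such a $\vartheta$.

The contact structure is essential here.
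The Hessian comparison behind the monotonicity formula for minimal hypersurfaces gives only the proportion $e^{-2t}$.
With that estimate one would need $\vartheta>2$, which is false in general.

\subsection{Overview of this article}
\begin{itemize}
\item In \S\ref{sec:prelim}, we fix notation and state the automorphic input.
\item In \S\ref{sec:poincare}, we prove the Poincar\'e inequality on spheres.
\item In \S\ref{sec:vote}, we carry out the majority vote. The outcome, Theorem~\ref{thm:rigidity}, is a fixed point theorem for rank one lattices with large first eigenvalue.
\item In \S\ref{sec:covers}, we deduce Theorems~\ref{thm:covers} and~\ref{thm:cuts}.
\item In \S\ref{sec:proofmain}, we prove Theorems~\ref{thm:main} and~\ref{thm:geodesic}.
\item In \S\ref{sec:extensions}, we give further consequences and discuss sharpness.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic setup}
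In \S\S\ref{sec:prelim}--\ref{sec:covers}, $H$ is a connected simple Lie group of real rank one with finite center.
Let $\theta$ be a Cartan involution, let $\Fh=\Fk\oplus\mathfrak{p}$ be the corresponding decomposition of the Lie algebra, and let $K$ be the maximal compact subgroup with Lie algebra $\Fk$.
The group $K$ is connected, and $\mathrm{d}k$ denotes its Haar probability measure.

Choose $\mathrm{a}\in\mathfrak{p}$ so that the eigenvalues of $\ad(\mathrm{a})$ are $0$, $\pm1$, and possibly $\pm2$.
We write $\Fh_j$ for the eigenspaces and $a_t=\exp(t\mathrm{a})$.
Then $\theta\Fh_j=\Fh_{-j}$ and $[\Fh_1,\Fh_1]=\Fh_2$.
With $A=\{a_t:t\in\R\}$ and $N=\exp(\Fh_1\oplus\Fh_2)$ we have the Iwasawa decomposition $H=KAN$.

Let $S=H/K$ with base point $o$, and scale the metric so that $t\mapsto a_to$ has unit speed.
The volume entropy of $S$ is
\begin{align*}
Q=\dim\Fh_1+2\dim\Fh_2.
\end{align*}
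For $\Hyp^n_\C$, $n\geq2$, this is the normalization of \S\ref{sec:intro-ball} and $Q=2n$. For $\Hyp^n_\R$ the curvature is $-1$ and $Q=n-1$.

For $r>0$ set
\begin{align*}
B_r=\{h\in H:\dist(o,ho)\leq r\}.
\end{align*}
This is a compact, symmetric, bi-$K$-invariant neighborhood of the identity, and $B_rB_{r'}=B_{r+r'}$ because $S$ is a geodesic space.
A random element of $B_r$ is always distributed according to the normalized Haar measure.

Given a lattice $\Lambda<H$, we denote by $\mu$ the $H$-invariant probability measure on $\Lambda\backslash H$.
Left $\Lambda$-invariant functions and sets on $H$ are identified with functions and sets on $\Lambda\backslash H$, and $h.f(x)=f(xh)$.
Implicit constants may depend on $H$. They never depend on the lattice, and any other dependence is indicated by a subscript.

\subsection{Spherical averages}
For $f\in L^2(\Lambda\backslash S)=L^2(\Lambda\backslash H)^K$ and $t\geq0$ define
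\begin{align*}
P_tf(x)=\int_Kf(xka_t)\de k.
\end{align*}

\begin{lemma}\label{lem:decay}
Let $0<\vartheta\leq Q/2$ and suppose that $\lambda_1(\Lambda\backslash S)\geq\vartheta(Q-\vartheta)$.
Then the norm of $P_t$ on $L^2_0(\Lambda\backslash S)$ is $\ll(1+t)e^{-\vartheta t}$.
\end{lemma}

\begin{proof}
We use standard facts on spherical functions, see \cite[Ch.~IV]{Helgason}.
Let $\beta$ be a Busemann function vanishing at $o$.
The spherical function with Laplace eigenvalue $z(Q-z)$ is
\begin{align*}
\varphi_z(t)=\int_Ke^{-z\beta(ka_to)}\de k,
\end{align*}
and $P_t$ is the function of the Laplacian that takes the value $\varphi_z(t)$ at $z(Q-z)$.
On $L^2_0(\Lambda\backslash S)$ we only need $z\in[\vartheta,Q/2]\cup(Q/2+i\R)$.
For these $z$, the bound $|\beta(ka_to)|\leq t$ gives
\begin{align*}
|\varphi_z(t)|\leq e^{(Q/2-\vartheta)t}\varphi_{Q/2}(t).
\end{align*}
Finally, $\varphi_{Q/2}(t)\ll(1+t)e^{-Qt/2}$ by Harish-Chandra's estimate.
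\end{proof}

\subsection{Congruence lattices}
Let $\BL$ be a simply connected $\Q$-almost simple group such that $\BL(\R)$ is the product of $\SU(n,1)$ and a compact group, and let $\BL(\R)\to\PU(n,1)$ be a continuous surjection.
A lattice in $\PU(n,1)$ is called a \emph{congruence lattice} if, for some such data, it contains the image of a congruence subgroup of $\BL(\Q)$.

\begin{theorem}[Bergeron and Clozel \cite{BC05,BC17}]\label{thm:BC}
Let $n\geq2$ and let $\Lambda<\PU(n,1)$ be a congruence lattice.
Then $\lambda_1(\Lambda\backslash\Hyp^n_\C)$ is at least $\frac{84}{25}$ if $n=2$, and at least $4(n-1)$ if $n\geq3$. In particular,
\begin{align}\label{eq:BC}
\lambda_1(\Lambda\backslash\Hyp^n_\C)\geq 2n-1+\tfrac{9}{25}=Q-1+\tfrac{9}{25}.
\end{align}
\end{theorem}

Only \eqref{eq:BC} will be used, and any positive constant depending on $n$ would serve in place of $\frac9{25}$.
When $\BL$ comes from a Hermitian form over a CM field, \eqref{eq:BC} already follows from the case $n=2$: the restriction principle of Burger and Sarnak \cite{BurgerSarnak} gives $\lambda_1\geq\frac65(2n-\frac65)$.

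\subsection{Almost constant sections}
Let $\Lambda<H$ be a lattice and let $F$ be a nonempty countable set with a left $\Lambda$-action.

\begin{definition}\label{def:section}
A \emph{section} is a Borel map $s:H\to F$ with $s(\gamma x)=\gamma s(x)$ for all $\gamma\in\Lambda$ and $x\in H$.
For $h\in H$ we put
\begin{align*}
\ell_s(h)=\mu(\{x:s(xh)\neq s(x)\}).
\end{align*}
The \emph{defect} of $s$ is $\df(s)=\sup_{h\in B_1}\ell_s(h)$.
\end{definition}

Since $\Lambda$ has a Borel fundamental domain in $H$, any equivariant Borel map defined on a $\Lambda$-invariant Borel subset of $H$ extends to a section.
The invariance of $\mu$ gives $\ell_s(hh')\leq\ell_s(h)+\ell_s(h')$, and hence
\begin{align}\label{eq:subadditive}
\ell_s(h)\leq\lceil r\rceil\df(s)\qquad\text{for all }h\in B_r.
\end{align}

For probability measures $p,q$ on $F$ let
\begin{align*}
D(p,q)=1-\sum_{y\in F}p(y)q(y)
\end{align*}
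be the probability that independent samples from $p$ and $q$ differ.
The function $D$ is symmetric, affine in each variable, and satisfies the triangle inequality.
It need not vanish on the diagonal.

\begin{lemma}\label{lem:majority}
If $D(p,q)<\frac12$, there exists $y\in F$ with $p(y)>\frac12$ and $q(y)>\frac12$.
\end{lemma}

\begin{proof}
The sum $\sum_yp(y)q(y)$ exceeds $\frac12$ and is at most the largest atom of either measure.
So there are $y_1,y_2$ with $u=p(y_1)>\frac12$ and $v=q(y_2)>\frac12$.
If $y_1\neq y_2$, then $q(y_1)\leq1-v$, while every atom of $q$ is at most $v$. This gives
\begin{align*}
\sum_yp(y)q(y)\leq u(1-v)+(1-u)v=\tfrac12-2(u-\tfrac12)(v-\tfrac12)<\tfrac12,
\end{align*}
a contradiction.
\end{proof}

\section{A Poincar\'e inequality on spheres}\label{sec:poincare}

The following lemma is the only place where the relation $[\Fh_1,\Fh_1]=\Fh_2$ is used.

\begin{lemma}[Horizontal chains]\label{lem:chains}
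Let $t\geq0$. Every element of $K$ can be written as a product $k_1\cdots k_J$ with $1\leq J\ll e^t$, where $k_j\in K$ and $a_{-t}k_ja_t\in B_1$ for all $j$.
\end{lemma}

\begin{proof}
Put $\Fk_j=\{Y+\theta Y:Y\in\Fh_j\}$, so that $\Fk=\Fk_0\oplus\Fk_1\oplus\Fk_2$.
For $Y,Y'\in\Fh_1$ we have
\begin{align*}
[Y+\theta Y,Y'+\theta Y']\in[Y,Y']+\theta[Y,Y']+\Fk_0.
\end{align*}
As $[\Fh_1,\Fh_1]=\Fh_2$, the subspace $V=\Fk_0\oplus\Fk_1$ generates the Lie algebra $\Fk$.

Fix a norm on $\Fh$ and let $\Omega=\{\exp(Y):Y\in V,\ \|Y\|\leq1\}$.
The abstract group generated by $\Omega$ is arcwise connected.
It is therefore a Lie subgroup whose Lie algebra contains $V$, and so it equals $K$.
By Baire's theorem some power of the compact symmetric set $\Omega$ has interior in $K$.
By compactness, $K=\Omega^{J_0}$ for some $J_0$ depending only on $H$.

Since $V\subset\Fh_{-1}\oplus\Fh_0\oplus\Fh_1$, we have $\|\Ad(a_{-t})Y\|\ll e^t\|Y\|$ for $Y\in V$.
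Hence there is a positive integer $J_1\ll e^t$ such that $a_{-t}\exp(Y/J_1)a_t\in B_1$ for all $Y\in V$ with $\|Y\|\leq1$.
Writing $\exp(Y)=\exp(Y/J_1)^{J_1}$ proves the lemma with $J=J_0J_1$.
\end{proof}

Now let $s:H\to F$ be a section. For $x\in H$ we introduce three objects.
\begin{itemize}
\item $p_x$ is the law of $s(xb)$ for a random $b\in B_1$.
\item $\psi(x)$ is the probability that $s(xb)\neq s(xb')$ for independent random $b,b'\in B_2$.
\item $q^t_x=\int_Kp_{xka_t}\de k$ is the distribution of votes on the sphere of radius $t$.
\end{itemize}
By Fubini's theorem these are Borel in $x$, and $q^t_{\gamma x}=\gamma_*q^t_x$ for $\gamma\in\Lambda$.
The function $\psi$ is left $\Lambda$-invariant. It is also right $K$-invariant, since $KB_2=B_2$.
Its integral is the average of $\ell_s(b^{-1}b')$ over $b,b'\in B_2$, so \eqref{eq:subadditive} gives
\begin{align}\label{eq:psi}
0\leq\psi\leq1,\qquad\int\psi\de\mu\leq4\df(s).
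\end{align}
If $h\in B_1$, then $B_1$ and $hB_1$ are subsets of $B_2$ of a fixed positive relative measure. Therefore
\begin{align}\label{eq:onestep}
D(p_x,p_{xh})\ll\psi(x)\qquad\text{for all }x\in H,\ h\in B_1.
\end{align}

\begin{proposition}\label{prop:poincare}
For all $t\geq0$, $x\in H$, and $h\in B_1$ we have
\begin{align*}
D(q^t_x,q^t_{xh})\ll e^tP_t\psi(x).
\end{align*}
\end{proposition}

\begin{proof}
Fix $x$ and $t$, and put $\Phi(k,k')=D(p_{xka_t},p_{xk'a_t})$ for $k,k'\in K$.
Let $k'\in K$ and write $k'=k_1\cdots k_J$ as in Lemma~\ref{lem:chains}.
By the triangle inequality and the right invariance of $\mathrm{d}k$,
\begin{align*}
\int_K\Phi(k,kk')\de k
\leq\sum_{j=1}^J\int_K\Phi(kk_1\cdots k_{j-1},kk_1\cdots k_j)\de k
=\sum_{j=1}^J\int_K\Phi(k,kk_j)\de k.
\end{align*}
We have $xkk_ja_t\in xka_tB_1$, so $\Phi(k,kk_j)\ll\psi(xka_t)$ by \eqref{eq:onestep}.
Each of the $J\ll e^t$ terms is thus $\ll P_t\psi(x)$. Integrating over $k'$ gives
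\begin{align}\label{eq:samesphere}
\int_K\int_K\Phi(k,k')\de k\de k'\ll e^tP_t\psi(x).
\end{align}

Next we compare the spheres around $x$ and $xh$.
For $k\in K$ write $hk=\kappa(k)w$ with $\kappa(k)\in K$ and $w\in AN$.
The map $\kappa$ is the action of $h$ on $K\simeq H/AN$.
It is a diffeomorphism whose Jacobian is bounded above and below uniformly for $h$ in the compact set $B_1$. Hence
\begin{align}\label{eq:jacobian}
\int_K\phi(\kappa(k))\de k\ll\int_K\phi(k)\de k
\end{align}
for every Borel function $\phi\geq0$ on $K$.

The function $r\mapsto\dist(a_ro,wa_ro)$ is convex because $S$ has nonpositive curvature.
It is bounded for $r\geq0$ because $a_{-r}wa_r$ is.
So it is non-increasing, and
\begin{align*}
\dist(a_to,wa_to)\leq\dist(o,wo)=\dist(o,ho)\leq1.
\end{align*}
This means that $hka_t\in\kappa(k)a_tB_1$.
Using the triangle inequality and \eqref{eq:onestep} once more, we obtain
\begin{align*}
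D(q^t_{xh},q^t_x)&=\int_K\int_KD(p_{xhka_t},p_{xk'a_t})\de k\de k'\\
&\ll\int_K\psi(x\kappa(k)a_t)\de k+\int_K\int_K\Phi(\kappa(k),k')\de k\de k'.
\end{align*}
The proposition follows from \eqref{eq:jacobian} and \eqref{eq:samesphere}.
\end{proof}

\section{Majority vote}\label{sec:vote}

The next theorem involves no arithmetic. Its constants depend neither on the lattice nor on the set $F$.
For Kazhdan groups, statements of this kind are known as local rigidity of cocycles, see for instance \cite{Furman}.

\begin{theorem}[Almost constant sections are close to fixed points]\label{thm:rigidity}
Suppose that $Q>2$ and let $\eta>0$.
There exists $\varepsilon_0>0$, depending only on $H$ and $\eta$, with the following property.
Let $\Lambda<H$ be a lattice with
\begin{align}\label{eq:gap}
\lambda_1(\Lambda\backslash S)\geq Q-1+\eta,
\end{align}
let $F$ be a countable $\Lambda$-set, and let $s:H\to F$ be a section with $\df(s)\leq\varepsilon_0$.
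Then $\Lambda$ fixes a point $y\in F$ such that
\begin{align*}
\mu(\{x:s(x)\neq y\})\ll_\eta\df(s).
\end{align*}
\end{theorem}

We prove it by iterating the following step.

\begin{proposition}[One round of voting]\label{prop:vote}
Suppose that $Q>2$ and let $\eta>0$.
There exists $\varepsilon_0=\varepsilon_0(H,\eta)>0$ such that, whenever \eqref{eq:gap} holds and $s$ is a section with $\df(s)\leq\varepsilon_0$, there is a section $s'$ with
\begin{align*}
\df(s')\leq\tfrac12\df(s)\qquad\text{and}\qquad\mu(\{s'\neq s\})\ll_\eta\df(s).
\end{align*}
\end{proposition}

\begin{proof}
The function $\vartheta\mapsto\vartheta(Q-\vartheta)$ takes the value $Q-1$ at $\vartheta=1<Q/2$.
We may therefore choose $\vartheta\in(1,Q/2]$, depending only on $Q$ and $\eta$, with $\vartheta(Q-\vartheta)\leq Q-1+\eta$.
Write $\varepsilon=\df(s)$ and let $t\geq1$ be an integer to be chosen below. Define
\begin{align*}
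s'(x)=\begin{cases}
y&\text{if }y\in F\text{ satisfies }q^t_x(y)>\frac12,\\
s(x)&\text{if there is no such }y.
\end{cases}
\end{align*}
This map is Borel and equivariant, so it is a section.

Let $h\in B_1$. If $s'(x)\neq s'(xh)$, then $D(q^t_x,q^t_{xh})\geq\frac12$ by Lemma~\ref{lem:majority}.
In that case $P_t\psi(x)\gg e^{-t}$ by Proposition~\ref{prop:poincare}.
Chebyshev's inequality gives
\begin{align*}
\df(s')\ll e^{2t}\|P_t\psi\|_{2}^2.
\end{align*}
By \eqref{eq:psi} we have $\|\psi\|_2^2\leq\int\psi\de\mu\leq4\varepsilon$.
We split the $K$-invariant function $\psi$ into its mean and its component in $L^2_0(\Lambda\backslash S)$, and apply Lemma~\ref{lem:decay} to the latter.
This yields a constant $C=C(H)$ with
\begin{align*}
\df(s')\leq C\Big(e^{2t}\varepsilon+(1+t)^2e^{-2(\vartheta-1)t}\Big)\varepsilon.
\end{align*}
Since $\vartheta>1$, we can fix $t=t(H,\eta)$ with $C(1+t)^2e^{-2(\vartheta-1)t}\leq\frac14$.
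Taking $\varepsilon_0=(4Ce^{2t})^{-1}$ gives $\df(s')\leq\varepsilon/2$.

If $s'(x)\neq s(x)$, then $1-q^t_x(s(x))>\frac12$.
The integral of $1-q^t_x(s(x))$ with respect to $\mu$ is the average of $\ell_s(ka_tb)$ over $k\in K$ and $b\in B_1$.
By \eqref{eq:subadditive} this is at most $(t+1)\varepsilon$.
Hence $\mu(\{s'\neq s\})\leq2(t+1)\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Starting from $s_0=s$, Proposition~\ref{prop:vote} produces sections $s_j$ with
\begin{align*}
\df(s_j)\leq2^{-j}\df(s)\qquad\text{and}\qquad\mu(\{s_{j+1}\neq s_j\})\ll_\eta2^{-j}\df(s).
\end{align*}
By the Borel--Cantelli lemma, the sequence $s_j(x)$ is eventually constant for all $x$ in a conull $\Lambda$-invariant set.
Its limit extends to a section $s_\infty$ with $\mu(\{s_\infty\neq s_j\})\ll_\eta2^{-j}\df(s)$ for all $j\geq0$.
For $h\in B_1$,
\begin{align*}
\ell_{s_\infty}(h)\leq\df(s_j)+2\mu(\{s_\infty\neq s_j\})\to0\qquad(j\to\infty).
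\end{align*}
By \eqref{eq:subadditive}, $\ell_{s_\infty}$ vanishes on all of $H$.
Fubini's theorem then shows that $s_\infty$ is almost everywhere equal to a constant $y\in F$.
Equivariance forces $\gamma y=y$ for all $\gamma\in\Lambda$.
\end{proof}

\section{Covers and hypersurfaces}\label{sec:covers}

Throughout this section, $Q>2$ and $\Lambda<H$ is a lattice satisfying \eqref{eq:gap}.
By \eqref{eq:BC}, this applies with $\eta=\frac9{25}$ to every congruence lattice in $\PU(n,1)$, $n\geq2$.
Theorems~\ref{thm:covers} and~\ref{thm:cuts} are therefore special cases of Propositions~\ref{prop:covers} and~\ref{prop:cuts} below.

\begin{proposition}\label{prop:covers}
Let $\Delta<\Lambda$ be a subgroup of finite index $d$. Then
\begin{align}\label{eq:kazhdan}
\|f\|_2\ll_\eta d\sup_{h\in B_1}\|h.f-f\|_2\qquad\text{for all }f\in L^2_0(\Delta\backslash H).
\end{align}
Moreover, $\lambda_1(\Delta\backslash S)\gg_\eta d^{-2}$.
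\end{proposition}

\begin{proof}
Let $\nu$ be the invariant probability measure on $\Delta\backslash H$.
For a Borel set $E\subset\Delta\backslash H$ put
\begin{align*}
\ell_E(h)=\|h.1_E-1_E\|_1,\qquad\delta(E)=\sup_{h\in B_1}\ell_E(h).
\end{align*}
We first show that
\begin{align}\label{eq:cheeger}
\min\{\nu(E),1-\nu(E)\}\ll_\eta d\,\delta(E).
\end{align}
This is clear if $d\,\delta(E)>\varepsilon_0$, so assume the contrary.
Let $F$ be the set of all subsets of $\Delta\backslash\Lambda$, on which $\gamma\in\Lambda$ acts by right multiplication with $\gamma^{-1}$.
Its only fixed points are $\emptyset$ and $\Delta\backslash\Lambda$.
The formula
\begin{align*}
s(x)=\{\Delta\gamma\in\Delta\backslash\Lambda:\Delta\gamma x\in E\}
\end{align*}
defines a section, and
\begin{align*}
\nu(E)=\frac1d\int|s(x)|\de\mu(x),\qquad\ell_E(h)=\frac1d\int|s(xh)\triangle s(x)|\de\mu(x).
\end{align*}
Thus $\df(s)\leq d\,\delta(E)\leq\varepsilon_0$.
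By Theorem~\ref{thm:rigidity}, $s$ agrees with one of the two fixed points outside a set of measure $\ll_\eta d\,\delta(E)$.
This proves \eqref{eq:cheeger}.

The passage from sets to functions is Cheeger's argument.
For $h,b\in B_1$ we have $\ell_E(h)\leq\ell_E(hb)+\ell_E(b)$.
Averaging over $b$ gives $\delta(E)\ll\int_{B_2}\ell_E(b)\de b$.
It suffices to prove \eqref{eq:kazhdan} for real-valued $f$.
Let $m_f$ be a median of $f$, and let $\phi$ be the positive or the negative part of $f-m_f$.
For every $u>0$ the set $\{\phi^2>u\}$ has measure at most $\frac12$.
Applying \eqref{eq:cheeger} to these sets and integrating over $u$, we get
\begin{align*}
\|\phi\|_2^2\ll_\eta d\int_{B_2}\|b.\phi^2-\phi^2\|_1\de b\leq2d\,\|\phi\|_2\int_{B_2}\|b.\phi-\phi\|_2\de b.
\end{align*}
We have $|b.\phi-\phi|\leq|b.f-f|$ and $B_2=B_1B_1$, so $\|\phi\|_2\ll_\eta d\sup_{h\in B_1}\|h.f-f\|_2$.
Since $f$ has mean zero, $\|f\|_2\leq\|f-m_f\|_2$, and \eqref{eq:kazhdan} follows.

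Finally, suppose that $f$ is $K$-invariant and lies in the form domain of the Laplacian.
Any $h\in B_1$ can be written as $\exp(Y)k$ with $k\in K$ and $Y\in\mathfrak{p}$ of length at most one.
Hence $\|h.f-f\|_2\leq\|\nabla f\|_2$, and \eqref{eq:kazhdan} gives $\|f\|_2\ll_\eta d\,\|\nabla f\|_2$.
\end{proof}

\begin{proposition}\label{prop:cuts}
Suppose that $\Lambda$ acts freely on $S$, and let $M=\Lambda\backslash S$ and $m=\dim_\R M$.
There exists $c=c(H,\eta)>0$ such that the following holds for every closed set $Z\subset M$ with $\Haus^{m-1}(Z)<c\vol(M)$.
Some component $U$ of $M\setminus Z$ satisfies $\vol(M\setminus U)\ll_\eta\Haus^{m-1}(Z)$, and the map $\pi_1(U)\to\pi_1(M)$ is surjective.
\end{proposition}

\begin{proof}
Let $\tilde Z\subset S$ be the preimage of $Z$. It has volume zero.
Let $F$ be the set of connected components of the open set $S\setminus\tilde Z$, which is a countable $\Lambda$-set.
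Choose a section $s$ such that $s(x)$ is the component containing $xo$ whenever $xo\notin\tilde Z$.
We claim that
\begin{align}\label{eq:crofton}
\df(s)\ll\Haus^{m-1}(Z)/\vol(M).
\end{align}

Fix $h\in B_1$ and let $\sigma\subset S$ be the geodesic segment from $o$ to $ho$.
If $s(x)\neq s(xh)$, then the image of $x\sigma$ in $M$ meets $Z$.
Consider a ball of radius $r\leq1$ in $M$, and choose an $r$-dense subset of $\sigma$ with $\ll r^{-1}$ points.
If the image of $x\sigma$ meets the ball, then for one of these points $z$ the image of $xz$ lies in the concentric ball of radius $2r$.
For fixed $z$, the image of $xz$ is uniformly distributed in $M$.
Hence the set of such $x$ has measure
\begin{align*}
\ll r^{-1}\cdot r^m/\vol(M)=r^{m-1}/\vol(M).
\end{align*}
Summing over a cover of $Z$ by small balls and taking the infimum over such covers gives \eqref{eq:crofton}.

If $c$ is small enough, Theorem~\ref{thm:rigidity} applies.
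It provides a $\Lambda$-invariant component $\tilde U$ of $S\setminus\tilde Z$ whose image $U$ satisfies the volume bound.
The set $U$ is a component of $M\setminus Z$, and its full preimage in $S$ is the connected set $\tilde U$.
So $\pi_1(U)$ surjects onto $\Lambda=\pi_1(M)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

It remains to see that periodic orbits are covers of bounded degree of congruence quotients.
The following standard consequence of the Borel density theorem is stated so as to include totally geodesic submanifolds.

\begin{lemma}\label{lem:congruence}
Let $W<\G(\R)$ be a closed subgroup and let $\rho:W\to\PU(n,1)$ be a continuous surjective homomorphism with compact kernel.
If $W\cap\G(\Z)$ is a lattice in $W$, then $\rho(W\cap\G(\Z))$ is a congruence lattice.
\end{lemma}

\begin{proof}
The image is a lattice because $\ker\rho$ is compact.
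The Lie algebra of $W$ is a direct sum of ideals $\Fh'\oplus\Fc$, where $\Fh'\simeq\mathfrak{su}(n,1)$ and $\Fc$ is the Lie algebra of $\ker\rho$.
Both summands are algebraic and $W$ has finitely many components, so the Zariski closure of $W$ has the same real Lie algebra.

Let $\mathbf{M}$ be the identity component of the Zariski closure of $W\cap\G(\Z)$.
It is a $\Q$-group, and its real Lie algebra $\Fl$ lies in $\Fh'\oplus\Fc$.
The projection of $\Fl$ to $\Fh'$ is nonzero, as $\mathbf{M}(\R)$ is not compact.
It is also normalized by a lattice in $\PU(n,1)$, so it equals $\Fh'$ by the Borel density theorem.
A Levi subalgebra of $\Fl$ therefore contains a copy of $\mathfrak{su}(n,1)$.
This copy projects trivially to the compact algebra $\Fc$, and so $\Fl=\Fh'\oplus(\Fl\cap\Fc)$.

In particular, $\mathbf{M}$ is reductive.
Let $\BL$ be the simply connected cover of the $\Q$-almost simple factor of $\mathbf{M}$ whose Lie algebra contains $\Fh'$.
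Then $\BL(\R)$ is connected, is the product of $\SU(n,1)$ and a compact group, and maps into $W$.
The preimage of $\G(\Z)$ under the $\Q$-morphism $\BL\to\G$ contains a congruence subgroup of $\BL(\Q)$.
Its image in $\PU(n,1)$ lies in $\rho(W\cap\G(\Z))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $H$ is the image of a linear semisimple group, so it is closed and has finite center.
If $H$ has property (T), the conclusion holds for all unitary representations without invariant vectors.
By the classification of simple Kazhdan groups \cite{BHV}, we may thus assume that $H$ is locally isomorphic to $\SU(n,1)$ with $n\geq2$.
Since $B_1$ lies in a power of $B$, we may also assume $B=B_1$.

A periodic orbit on $\Gamma\backslash G$ is finitely covered by a periodic orbit on $(\Gamma\cap\Gamma_0)\backslash G$, and functions lift isometrically.
We may therefore suppose that $\Gamma<\Gamma_0$.
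Let $xH=\Gamma gH$ be periodic, and put
\begin{align*}
\Delta=H\cap g^{-1}\Gamma g,\qquad\Lambda=H\cap g^{-1}\Gamma_0g.
\end{align*}
These are lattices in $H$ with $[\Lambda:\Delta]\leq[\Gamma_0:\Gamma]$, and $xH\simeq\Delta\backslash H$.

Apply Lemma~\ref{lem:congruence} to $W=\pi^{-1}(gHg^{-1})$ and the natural map $W\to H\to\PU(n,1)$.
It shows that the image of $\Lambda$ in $\PU(n,1)$ is a congruence lattice.
By Theorem~\ref{thm:BC}, $\Lambda$ satisfies \eqref{eq:gap} with $\eta=\frac9{25}$.
The theorem now follows from \eqref{eq:kazhdan}.
\end{proof}

For Theorem~\ref{thm:geodesic} we need the following result, which Baldi and Ullmo \cite{BaldiUllmo} also proved for complex submanifolds.
A proper totally geodesic submanifold is \emph{maximal} if it lies in no proper one of larger dimension.

\begin{theorem}[{\cite[Theorem~1.1]{BFMS}}]\label{thm:BFMS}
A non-arithmetic complex hyperbolic manifold of finite volume and complex dimension at least two contains only finitely many maximal properly immersed totally geodesic submanifolds of real dimension at least two.
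\end{theorem}

In these dimensions, a totally geodesic submanifold is properly immersed if and only if it has finite volume.

\begin{proof}[Proof of Theorem~\ref{thm:geodesic}]
Let $\Gamma<\PU(r,1)$ be a lattice with $r\geq2$.
Call a complex totally geodesic subspace $S'\subset\Hyp^r_\C$ \emph{admissible} if its complex dimension is at least two and its stabilizer $\Gamma_{S'}$ acts on it with finite covolume.
We show by induction on $r$ that $\lambda_1(\Gamma_{S'}\backslash S')$ is bounded below uniformly over admissible $S'$.
Passing to a finite cover cannot increase $\lambda_1$, so we are free to replace $\Gamma$ by a subgroup of finite index.

Suppose first that $\Gamma$ is arithmetic.
We may assume that $\Gamma<\Gamma_0$, in the notation of the introduction with $G=\PU(r,1)$.
Let $S'$ be admissible of complex dimension $n$.
Its stabilizer in $G$ maps onto $\PU(n,1)$ with compact kernel.
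Lemma~\ref{lem:congruence}, applied to the preimage of this stabilizer under $\pi$, shows that $(\Gamma_0)_{S'}$ acts on $S'$ through a congruence lattice.
The image of $\Gamma_{S'}$ has index at most $[\Gamma_0:\Gamma]$ in that lattice, and Theorem~\ref{thm:covers} gives the required bound.

Suppose now that $\Gamma$ is non-arithmetic and torsion-free.
The single quotient $\Gamma\backslash\Hyp^r_\C$ has $\lambda_1>0$, which settles the case $r=2$.
By Theorem~\ref{thm:BFMS}, every other admissible subspace $S'$ is, after translation by $\Gamma$, contained in one of finitely many proper totally geodesic subspaces $S_i$ with $\Gamma_{S_i}\backslash S_i$ of finite volume.
Such an $S_i$ is complex, since it contains $S'$.

The $\Gamma$-translates of $S_i$ form a locally finite family, so only finitely many of them contain $S'$.
The group $\Gamma_{S'}$ permutes these translates, and hence $\Gamma_{S'}\cap\Gamma_{S_i}$ has finite index in $\Gamma_{S'}$.
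It follows that $S'$ is admissible for the lattice induced by $\Gamma_{S_i}$ on $S_i$, and that
\begin{align*}
\lambda_1(\Gamma_{S'}\backslash S')\geq\lambda_1\big((\Gamma_{S'}\cap\Gamma_{S_i})\backslash S'\big).
\end{align*}
The induction hypothesis, applied to the finitely many $S_i$, completes the proof.
\end{proof}

\section{Extensions}\label{sec:extensions}

\subsection{Systoles and homology covers}
We record three consequences for the first cohomology.

\begin{corollary}\label{cor:systole}
Let $M$ be a closed congruence complex hyperbolic manifold of complex dimension $n\geq2$, and let $c_n$ be as in Theorem~\ref{thm:cuts}.
\begin{enumerate}
\item Let $R$ be an abelian group. If a Lipschitz cycle represents a nonzero class in $H_{2n-1}(M;R)$, then its support $Z$ satisfies $\Haus^{2n-1}(Z)\geq c_n\vol(M)$.
\item Every smooth closed $1$-form $\omega$ representing a nonzero integral class satisfies
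\begin{align*}
\int_M|\omega|\geq c_n\vol(M)\qquad\text{and}\qquad\int_M|\omega|^2\geq c_n^2\vol(M).
\end{align*}
\item For every integer $q\geq2$, the cover of $M$ with deck group $H_1(M;\Z/q\Z)$ has $\lambda_1\gg_nq^{-2}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The Poincar\'e dual of the class is a nonzero homomorphism $\pi_1(M)\to R$ that vanishes on all loops in $M\setminus Z$.
So the conclusion of Theorem~\ref{thm:cuts} fails for $Z$.

(2) Write $\omega=\mathrm{d}u$ for a smooth map $u:M\to\R/\Z$.
The form $\omega$ is exact on the complement of any level set of $u$.
By Theorem~\ref{thm:cuts}, each level set therefore has measure at least $c_n\vol(M)$.
The coarea formula gives the first inequality, and Cauchy--Schwarz gives the second.

(3) Decompose the functions on the cover under the characters of the deck group.
Each isotypic component consists of functions on a cyclic cover of $M$ of degree at most $q$.
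Theorem~\ref{thm:covers} applies to these covers.
\end{proof}

\subsection{Sharpness}\label{sec:sharp}

\subsubsection{The dependence on the degree}
Kazhdan \cite{Kazhdan} constructed closed congruence complex hyperbolic manifolds $M$ with positive first Betti number.
Let $u:M\to\R/\Z$ represent a primitive class.
On the associated cyclic cover of degree $d\geq2$, the map $u$ lifts to a map $\tilde u$ with values in $\R/d\Z$.
The function $\exp(2\pi i\tilde u/d)$ has mean zero and Rayleigh quotient $\ll_ud^{-2}$.
So the exponent in Theorem~\ref{thm:covers} cannot be improved.

\subsubsection{The threshold $Q-1$}
Let $n\geq4$.
Congruence real hyperbolic $n$-manifolds defined by quadratic forms satisfy $\lambda_1\geq n-2=Q-1$ by \cite{BC13}. This is \eqref{eq:gap} with $\eta=0$.
By Millson \cite{Millson}, there is a closed manifold $M$ of this kind containing an embedded, two-sided, non-separating totally geodesic hypersurface $Z$.

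Let $M_j\to M$ be principal congruence covers whose levels tend to infinity.
The group $\pi_1(Z)$ fixes an integral vector whose orbit under $\pi_1(M)$ is infinite.
Reducing this orbit modulo the level shows that the number of components of the preimage of $Z$ in $M_j$ tends to infinity.
The deck group permutes these components transitively, and their union is nonzero in real homology.
Hence any one component $Z_j$ is non-separating, and
\begin{align*}
\vol(Z_j)/\vol(M_j)\to0.
\end{align*}
The double cover of $M_j$ dual to $Z_j$ is connected and is made of two copies of $M_j\setminus Z_j$.
Consider the function that equals $\pm1$ on the two copies, interpolated linearly across collars of fixed width.
It shows that the first eigenvalue of this cover tends to zero.

Thus Theorem~\ref{thm:rigidity} and both propositions of \S\ref{sec:covers} fail for $\eta=0$, and Theorems~\ref{thm:covers} and~\ref{thm:cuts} have no real hyperbolic analogue.
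This construction does not disprove Theorem~\ref{thm:main} for $H=\SO(n,1)$, since it does not produce double covers induced from a single cover of a fixed ambient space.
A proof in that case would have to make use of the ambient space.

\end{document}
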